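\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Multidimensional Toda Lattices and Random Matrices with a Source:\\ Universality of the Pearcey Kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

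\begin{document}
\maketitle

\begin{abstract}
The weights $e^{-N(V(x)-c_kx)}$ generate solutions of the multidimensional Toda lattice whose $\tau$-functions are partition functions of the random matrix model with external source. In this model a gap in the spectrum can close at a cubic cusp. We prove that the Christoffel--Darboux kernel of the multiple orthogonal polynomials has the Pearcey kernel as its double scaling limit at such a cusp. The polynomial $V$ and the bounded source are arbitrary, apart from a separation condition which is automatic for a fixed number of weights taken in positive proportions. The critical window is located by the finite-$N$ spectral curve. For convex $V$ we show that the equilibrium measure determines the Pearcey parameter.
\end{abstract}

\noindent\textit{Key words:} multiple orthogonal polynomials; Toda lattice; random matrices with external source; spectral curve; Pearcey kernel; universality

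\noindent\textit{Mathematics Subject Classification:} 42C05; 60B20; 37K10

\section{Introduction}

The multidimensional Toda lattice
\begin{equation}\label{toda}
\dot a_{\vec n,k}=a_{\vec n,k}(b_{\vec n-\vec e_k,k}-b_{\vec n,k}),\qquad
\dot b_{\vec n,k}=\sum_{j=1}^r(a_{\vec n,j}-a_{\vec n+\vec e_k,j}),\qquad \vec n\in\mathbb Z_+^r,
\end{equation}
was introduced by Aptekarev, Derevyagin, Miki and Van Assche \cite{ADMV}. It is solved by the nearest-neighbor recurrence coefficients of the \textit{multiple orthogonal polynomials} (m-OPs) of the measures $e^{-tx}d\mu_k(x)$, for as long as this system is perfect. One family which is perfect at all times is
\begin{equation}\label{weights}
d\mu_k(x)=e^{-N(V(x)-c_kx)}dx,\qquad 1\le k\le r.
\end{equation}
Here $V$ is a real polynomial of even degree at least $2$ with positive leading coefficient, and the $c_k$ are distinct real numbers, which the flow translates. For $|\vec n|=N$ the $\tau$-function is, up to an elementary factor, the partition function of the \textit{matrix model with external source}
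\begin{equation}\label{model}
Z_N^{-1}e^{-N\Tr(V(M)-AM)}dM .
\end{equation}
The matrices are $N\times N$ Hermitian, and $A$ has the eigenvalue $c_k$ with multiplicity $n_k$. The eigenvalues of $M$ form a determinantal process \cite{BK04} with the \textit{Christoffel--Darboux kernel}
\[
K_N(x,x')=\sum_{j=0}^{N-1}P_{\vec n_j}(x)Q_{\vec n_{j+1}}(x'),
\]
where $(\vec n_j)$ is an increasing lattice path from $0$ to $\vec n$, and $P$, $Q$ are the type~II polynomials and the type~I functions of \eqref{weights}.

For $r\ge2$ there is a phenomenon which ordinary orthogonal polynomials with polynomial potential do not show. A gap in the spectrum can close at a \textit{cusp}, where the density vanishes like $|x-E|^{1/3}$. For $V=x^2/2$ and the source $\pm c$, Br\'ezin and Hikami \cite{BH} found that the local limit there is the \textit{Pearcey kernel}. Proofs are in \cite{BK07,TW}, and extensions to other sources in \cite{AOM,CP}. The same limit has been established for matrices with independent entries \cite{EKS} and for lozenge tilings \cite{HYZ}.

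The Pearcey kernel is expected at the cusps of \eqref{model} for every $V$. The Riemann--Hilbert method needs a global equilibrium problem, and it has been carried through for even $V$ and a symmetric source $\pm c$ \cite{ALT,BDK}. The cusp of the symmetric quartic model is treated in \cite{WX}. For general $V$ and $r=2$, Mart\'inez-Finkelshtein and Silva \cite{MFS} studied the local behavior of the density under a boundedness hypothesis, but not the limit of the kernel. In this paper we obtain the Pearcey limit for general $V$ and general sources. No symmetry is assumed, the spectral curve may have any genus, and $r$ may be as large as $N$.

Let $N\to\infty$ along any sequence of integers. Our assumptions are the following.
\begin{itemize}
\item[(A1)] The eigenvalues of $A$ lie in a fixed compact set $\cC\subset\R$. The potential $V$ may depend on $N$, but its degree is fixed and it converges to a polynomial of the same degree, also written $V$. The mean eigenvalue distribution of $M$ converges weakly to a probability measure $\mu$.
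\item[(A2)] Near a point $E$ the measure $\mu$ has a density $\rho$, and $\rho(x)\sim\frac{\sqrt3}{2\pi}|(x-E)/\beta|^{1/3}$ as $x\to E$, for some $\beta>0$.
\item[(A3)] The number $\xi_0=V'(E)+\int(x-E)^{-1}d\mu(x)$ does not belong to $\cC$.
\end{itemize}
Put $\tr=N^{-1}\Tr$. The \textit{finite-$N$ spectral curve} is the zero set of
\begin{equation}\label{FN}
F_N(z,\xi)=\xi-V'(z)+\E\tr\left[\frac{V'(M)-V'(z)}{M-z}\,(\xi-A)^{-1}\right].
\end{equation}
We show in Proposition~\ref{curve} that near $(E,\xi_0)$ this curve is a graph $z=\zeta_N(\xi)$, and that $\zeta_N$ has exactly one inflection point $\xi_N$ there. Define
\begin{gather*}
E_N=\zeta_N(\xi_N),\qquad \kappa_N=\zeta_N'(\xi_N),\qquad \sigma_N=\kappa_N\sqrt{N/\beta},\\
\ell_N=\beta^{1/4}N^{-3/4},\qquad \omega_N=N\ell_N(V'(E_N)-\xi_N).
\end{gather*}
Then $E_N\to E$ and $\kappa_N\to0$. The Pearcey kernel with parameter $\sigma\in\R$ is
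\begin{equation}\label{pearcey}
K^{\rm Pe}_\sigma(u,v)=\frac1{(2\pi i)^2}\int_{-i\infty}^{i\infty}\!\int_\Gamma e^{\theta(S;u)-\theta(T;v)}\frac{dT\,dS}{T-S},\qquad
\theta(S;u)=-\frac{S^4}4+\frac{\sigma S^2}2-uS.
\end{equation}
The contour $\Gamma$ consists of a curve from $e^{-i\pi/4}\infty$ to $e^{i\pi/4}\infty$ in the right half-plane and a curve from $e^{3i\pi/4}\infty$ to $e^{-3i\pi/4}\infty$ in the left half-plane.

We can now state the main results.

\begin{Theorem}\label{T1}
Assume {\rm(A1)--(A3)}. If $\sigma_N\to\sigma\in\R$, then
\[
\ell_N\,e^{-\omega_N(u-v)}K_N(E_N+\ell_Nu,\,E_N+\ell_Nv)\longrightarrow K^{\rm Pe}_\sigma(u,v)
\]
uniformly on compact subsets of $\C^2$. In particular, all rescaled correlation functions converge to those of the Pearcey point process.
\end{Theorem}

The condition on $\sigma_N$ is the double scaling regime. It is realized in every family in which a gap opens at a cusp. The parameter of the family may be, for example, the strength of the source or the rescaled Toda time.

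\begin{Corollary}\label{C1}
Let $V$ and $A$ depend continuously on $\lambda\in[-1,1]$, and let {\rm(A1)} hold with limit $\mu_\lambda$ whenever $\lambda_N\to\lambda$. Let $\mu_0$ satisfy {\rm(A2)} and {\rm(A3)}. Suppose that for $\lambda<0$ the density of $\mu_\lambda$ is positive on a fixed neighborhood of $E$, and that for $\lambda>0$ its support has a gap which tends to $E$ as $\lambda\to0$. Then for every $\sigma\in\R$ there is a sequence $\lambda_N\to0$ along which the conclusion of Theorem~{\rm\ref{T1}} holds.
\end{Corollary}

\begin{Remark}
Suppose that $r$ is fixed, the $c_k$ have distinct limits and $n_k/N\to\nu_k>0$. Then (A3) follows from (A1) and (A2) for a suitable $\cC$, see Lemma~\ref{separation}. So in the usual setting of m-OPs every cusp is covered. For $V=x^2/2$ we have $\zeta_N(\xi)=\xi+\tr(\xi-A)^{-1}$, and the scaling is that of \cite{BK07,TW}.
\end{Remark}

\begin{Remark}
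The proof of Theorem~\ref{T1} uses only the form \eqref{density} of the eigenvalue density and integration by parts in $M$. It therefore applies without change to the two-matrix model, with density proportional to $e^{-N\Tr(V(M)+W(A)-AM)}$ and with the spectrum of $A$ restricted to a finite union $\cC$ of compact intervals.
\end{Remark}

For convex potentials the parameter $\sigma$ can be read off from macroscopic data. Let $\mu_N^*$ be the \textit{equilibrium measure} for the source $A=A_N$. By this we mean the limit as $j\to\infty$ of the mean eigenvalue distribution for the source $A_N\otimes I_{2^j}$. In Subsection~\ref{subsec:convex} we show that for convex $V$ this limit exists. Its spectral curve $\xi=V'(z)+\int(x-z)^{-1}d\mu_N^*(x)$ is again a graph $z=\zeta_N^*(\xi)$ near $(E,\xi_0)$. Define $E_N^*$ and $\sigma_N^*$ from $\zeta_N^*$ as above.

\begin{Theorem}\label{T2}
Let $V$ be fixed with $\min_\R V''>0$, and assume {\rm(A1)--(A3)}. If $\sigma_N^*\to\sigma\in\R$, then $\sigma_N\to\sigma$ and $E_N-E_N^*=o(N^{-1/2})$. In particular, if the spectral distribution of $A_N$ does not depend on $N$, then the conclusion of Theorem~{\rm\ref{T1}} holds with $\sigma=0$.
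\end{Theorem}

\begin{Remark}
For non-convex $V$ we do not prove that $\sigma_N$ agrees with the value predicted by the equilibrium measure. In both theorems the center $E_N$ is defined by \eqref{FN}. Zeros of higher order, such as the exponent $5/3$ found in \cite{MFS}, are not treated.
\end{Remark}

The proof is local and uses no Riemann--Hilbert problem. Its main object is the ratio of two $\tau$-functions which differ by one Christoffel and one Geronimus transformation, that is, by one forward and one backward step of the discrete-time lattice of \cite{ADMV}. In Section~\ref{sec:2} this ratio gives an exact formula for a variance. We combine it with the master loop equation, in the form used by Eynard \cite{Ey}, to show that a random version of the spectral curve is rigid near the cusp. In Section~\ref{sec:3} we show that the scaling limit of the ratio solves two differential equations of third order, and we solve them. Identifying a local limit from loop equations is the approach of Bourgade and Huang \cite{BoH} to the sine and Airy processes. Corollary~\ref{C1} and Theorem~\ref{T2} are proved in Section~\ref{sec:4}, which ends with examples of every even degree.

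\section{The spectral curve near a cusp}\label{sec:2}

\subsection{Preliminaries}

Positive constants $c,C$ do not depend on $N$, and $\|\cdot\|_p$ is the $L^p$ norm of a random variable. Let $\chi(z)=\det(z-M)$, and let $\Delta$ be the Vandermonde determinant. The joint density of the eigenvalues has the two forms \cite{BK04}
\begin{equation}\label{density}
p(x)=\Delta(x)\det[\psi_j(x_i)]_{i,j=1}^N=\Delta(x)^2\,I(x)\prod_{i=1}^Ne^{-NV(x_i)}.
\end{equation}
The $\psi_j$ form a basis of the span of the functions $x^le^{-N(V(x)-c_kx)}$, $l<n_k$. The function $I$ is a constant multiple of $\int\exp\big(N\sum_ix_i(\Omega^*A\Omega)_{ii}\big)d\Omega$, an integral over the unitary group. Thus in each variable $I$ is the Laplace transform of a positive measure on $[-Nc_*,Nc_*]$, where $c_*=\max_{c\in\cC}|c|$. We write $\chi_0(z)=\prod_{j\ge2}(z-x_j)$.

\begin{Lemma}\label{confine}
Let $V$ be continuous with $V(x)/|x|\to\infty$. The density of one eigenvalue is at most $\exp\big(-N[V(x)-(c_*+C)(1+|x|)]\big)$, where $C$ depends only on $\max_{[-1,1]}V$.
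\end{Lemma}

\begin{proof}
Given the other eigenvalues, $x_1$ has density proportional to $\chi_0^2Ie^{-NV}$. We have $I(x,\cdot)\le e^{Nc_*(1+|x|)}I(x',\cdot)$ for $|x'|\le1$. Expanding in Legendre polynomials gives $\chi_0(x)^2\le(C(1+|x|))^{2N}\int_{-1}^1\chi_0^2$. These two bounds prove the claim.
\end{proof}

So under (A1) all moments of $\|M\|$ are bounded, and $\mathbb P(\|M\|>C)\le e^{-N}$ for some $C$.

The operator $Kf=\int K_N(\cdot,x')f(x')dx'$ is the projection onto polynomials of degree less than $N$ for which $f-Kf$ is orthogonal to all $\psi_j$. By Cramer's rule and the Andr\'eief identity, $Kf$ is the expectation of the Lagrange interpolant of $f$ at the eigenvalues. Hence
\begin{equation}\label{Kint}
K_N(z,x_1)=N\int p(x)\frac{\chi_0(z)}{\chi_0(x_1)}\,dx_2\cdots dx_N.
\end{equation}
For $f_w(x)=1/(x-w)$, $w\notin\R$, the same fact gives
\begin{equation}\label{Lambda}
f_w-Kf_w=\Lambda(\cdot,w)f_w,\qquad\text{where}\quad \Lambda(z,w):=\E\frac{\chi(z)}{\chi(w)}.
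\end{equation}
The function $\Lambda$ is the $\tau$-function of the measures $\frac{x-z}{x-w}d\mu_k$ divided by that of the measures $d\mu_k$. The next identity is a confluent case of the known determinantal formulas for such ratios (see \cite{BOS} for one weight). We give a direct proof.

\begin{Lemma}\label{variance}
For every probability density of the form $\Delta(x)\det[\psi_j(x_i)]$, where the $\psi_j$ have finite moments,
\[
\Var\sum_i\frac1{x_i-w}=\frac{1-|\Lambda(\bar w,w)|^2}{4(\im w)^2}\le\frac1{4(\im w)^2}.
\]
If $Y$ is the real or the imaginary part of this sum, then $\E e^{a(Y-\E Y)}\le e^{a^2/(8(\im w)^2)}$ for all $a\in\R$.
\end{Lemma}

\begin{proof}
Write $f=f_w$ and $\bar f=f_{\bar w}$. The variance is the trace of $K\bar f(1-K)f$ on polynomials $P$ of degree less than $N$. Since $(1-K)(fP)=P(w)\Lambda(\cdot,w)f$, this operator has rank at most one, and its trace is $K[\bar ff\Lambda(\cdot,w)](w)$. Now $\bar ff=(f-\bar f)/(w-\bar w)$, and $K[f\Lambda(\cdot,w)]=0$ by \eqref{Lambda}. Since $\bar f\,(\Lambda(\cdot,w)-\Lambda(\bar w,w))$ is a polynomial of degree less than $N$, we also have
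\[
K[\bar f\Lambda(\cdot,w)]=\bar f\,\big(\Lambda(\cdot,w)-\Lambda(\bar w,w)\Lambda(\cdot,\bar w)\big).
\]
Evaluation at $w$ gives the formula. The second derivative of $\log\E e^{aY}$ is the variance of $Y$ for the density tilted by $e^{aY}$. That density has the same form, which gives the last claim.
\end{proof}

\subsection{Loop equations}

In the rest of this section $z$ is bounded and $\eta=\im z\in(0,1]$. Put
\[
G(z)=(M-z)^{-1},\quad s(z)=\tr G(z),\quad y(z)=V'(z)+s(z),\quad Q(z)=(V'(M)-V'(z))G(z).
\]
Let $y_N=\E y$ and $\delta=y-y_N$. Under (A1), $y_N$ converges to $y_\mu(z)=V'(z)+\int(x-z)^{-1}d\mu(x)$. By Lemma~\ref{variance},
\begin{equation}\label{delta}
\|\delta(z)\|_p\le C_p/(N\eta),\qquad p<\infty.
\end{equation}
The \textit{random spectral curve} is the zero set of
\[
\cF(z,\xi)=\xi-V'(z)-\tr\big[Q(z)(A-\xi)^{-1}\big],\qquad \E\cF=F_N.
\]
As $Q$ is a polynomial in $z$ and $M$, the function $\cF$ and its derivatives are bounded in every $L^p$, locally uniformly on $\C\times(\C\setminus\cC)$.

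Let $B$ be a function of $A$, and put
\[
\cJ_B(z)=\tr\big[G(z)(y(z)-A)B\big]+\tr\big[Q(z)B\big].
\]
Let $\partial_X$ be the derivative in $M$ in the direction $X$, extended linearly to complex matrices $X$. The vector field $M\mapsto GB$ has divergence $-\Tr G\,\Tr(GB)$. Integration by parts in \eqref{model} therefore gives
\begin{equation}\label{loop}
\E[R\,\cJ_B(z)]=N^{-2}\,\E[\partial_{G(z)B}R]
\end{equation}
for smooth $R(M)$ which grows, with its gradient, at most polynomially. Since $\|G\|\le1/\eta$, the choice $R=\overline{\cJ_B}$ gives
\begin{equation}\label{J2}
\|\cJ_B(z)\|_2\le CN^{-1}\eta^{-2}\qquad\text{for bounded }B.
\end{equation}
For $\xi\notin\cC$ put $B_j=(A-\xi)^{-j}$, $s_j=\tr(GB_j)$ and $q_j=\tr(QB_j)$. Then $s_0=s$ and
\begin{equation}\label{Jj}
\cJ_{B_j}=(y(z)-\xi)s_j-s_{j-1}+q_j,\qquad j\ge1.
\end{equation}
With $\xi=y_N(z)$ and $j=1$ this reads $\cF(z,y_N(z))=\delta s_1-\delta-\cJ_{B_1}$. Hence
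\begin{equation}\label{crude}
\|\cF(z,y_N(z))\|_2\le CN^{-1}\eta^{-2}\qquad\text{if }\operatorname{dist}(y_N(z),\cC)\ge c.
\end{equation}

\subsection{The limiting curve}

\begin{Proposition}\label{curve}
Assume {\rm(A1)}. Let $E\in\operatorname{supp}\mu$, and let $y_\mu(E+i\eta)\to\xi_0\in\R\setminus\cC$ as $\eta\to0$.
\begin{itemize}
\item[{\rm(a)}] In an upper half-disc around $E$, the function $y_\mu$ is a convergent power series in $(z-E)^{1/p}$ for some $p\in\{1,2,3\}$.
\item[{\rm(b)}] For continuous $g\ge0$ on $\cC$, the negative part of $\tr[Q(E)g(A)]$ tends to $0$ in $L^1$.
\item[{\rm(c)}] Assume also {\rm(A2)}. There are discs $\mathbb D$ around $\xi_0$ and $\mathbb D'$ around $E$ such that, for large $N$, the zero set of $F_N$ in $\mathbb D'\times\mathbb D$ is the graph of an analytic function $\zeta_N\colon\mathbb D\to\mathbb D'$ which is real on $\R$. In $\mathbb D'\times\mathbb D$ we have $|F_N(z,\xi)|\ge c|z-\zeta_N(\xi)|$. Moreover $\zeta_N\to\zeta$, where $\zeta(y_\mu(z))=z$ and
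\[
\zeta(\xi)=E-\beta(\xi-\xi_0)^3+O((\xi-\xi_0)^4).
\]
\end{itemize}
\end{Proposition}

The hypothesis on $y_\mu$ follows from (A2) and (A3) by dominated convergence.

\begin{proof}
Let $F$ be a limit point of the normal family $(F_N)$. By \eqref{crude}, $F(z,y_\mu(z))=0$ whenever $y_\mu(z)\notin\cC$. Since $F(E,\xi)\sim\xi$ at infinity, $\xi_0$ is a zero of $F(E,\cdot)$ of finite multiplicity $m$. By the Weierstrass preparation theorem, $y_\mu$ is a Puiseux series at $E$ with ramification index at most $m$. In particular $y_\mu$ is continuous up to $\R$ near $E$, and there are real $x$ arbitrarily close to $E$ with $\im y_\mu(x)>0$.

Apply \eqref{delta} and \eqref{J2} with $B=g(A)(A-y_N(z))^{-1}$. For fixed $z$ near such a point $x$ we obtain
\begin{equation}\label{subord}
\tr\big[Q(z)g(A)(A-y_\mu(z))^{-1}\big]-\tr\big[G(z)g(A)\big]\to0\quad\text{in }L^2.
\end{equation}
The second trace has nonnegative imaginary part. The first is Lipschitz in $(z,y_\mu(z))$ with values in $L^2$, uniformly in $N$. Let $z\to x$, take imaginary parts and divide by $\im y_\mu(x)$. We find that the negative part of $\tr[Q(x)g(A)|A-y_\mu(x)|^{-2}]$ tends to $0$ in $L^1$. Now let $x\to E$ and replace $g(c)$ by $(c-\xi_0)^2g(c)$. This proves (b).

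Let $d=\max_{c\in\cC}|c-\xi_0|$. Taking $g(c)=(c-\xi_0)^{-4}-d^{-2}(c-\xi_0)^{-2}$ in (b), we get
\begin{equation}\label{third}
\tfrac16\partial_\xi^3\cF(E,\xi_0)\le-d^{-2}\big(1-\partial_\xi\cF(E,\xi_0)\big)+o(1),
\end{equation}
where the error tends to $0$ in $L^1$. So $\partial_\xi F$ and $\partial^3_\xi F$ cannot both vanish at $(E,\xi_0)$. Thus $m\le3$, which proves (a).

Under (A2) the series must start with $y_\mu(z)=\xi_0+\alpha(z-E)^{1/3}$, $\alpha\ne0$. Hence $m=3$, and the three branches of this series account for all the roots. So $F$ is $z-\zeta(\xi)$ times a function which does not vanish at $(E,\xi_0)$, and $\zeta$ is real on $\R$. Since $\alpha^3$ is real and $\im y_\mu>0$ on both sides of $E$, we have $\arg\alpha=\pi/3$. Then (A2) gives $\alpha^3=-1/\beta$. The function $\zeta$ depends only on $\mu$. By \eqref{third}, $\partial_zF(E,\xi_0)\le-1/(\beta d^2)$ for every limit point $F$. The implicit function theorem gives (c).
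\end{proof}

After shrinking $\mathbb D$, the function $\zeta_N''$ has a unique zero $\xi_N$ in $\mathbb D$, this zero is real, and
\begin{equation}\label{cubic}
|\zeta_N(\xi)-E_N-\kappa_N(\xi-\xi_N)|\asymp|\xi-\xi_N|^3,\qquad \xi\in\mathbb D.
\end{equation}

\begin{Lemma}\label{separation}
Let $r$ be fixed, let the $c_k$ converge to distinct limits, and let $n_k/N\to\nu_k>0$. Under {\rm(A1)} and {\rm(A2)}, none of these limits equals $\xi_0$.
\end{Lemma}

\begin{proof}
Suppose that $c_k\to\xi_0$, and let $\Pi$ be the spectral projection of $A$ for $c_k$. Along a subsequence, $\E\tr(G\Pi)$ tends to the Stieltjes transform $\hat s$ of a positive measure of mass $\nu_k$ dominated by $\mu$, and $\E\tr(Q\Pi)$ tends to a real polynomial $q$. From $\E\cJ_\Pi=0$ we get $\hat s=q/(\xi_0-y_\mu)$. Since $\hat s(E+i\eta)$ is bounded, $q(E)=0$. Since $\im\hat s\ge0$ and $\rho>0$ on both sides of $E$, we have $q\ge0$ near $E$. Thus $q(E+i\eta)=O(\eta^2)$, while $\im y_\mu(E+i\eta)\ge c\eta^{1/3}$. So $\hat s(E+i\eta)=O(\eta^{5/3})$, which contradicts $\im\hat s(E+i\eta)\ge c\eta$.
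\end{proof}

\subsection{Rigidity of the random curve}

From here to the end of Section~\ref{sec:3} we assume the hypotheses of Theorem~\ref{T1}, so that $\kappa_N=O(N^{-1/2})$. The function $\cF$ depends on the eigenvectors of $M$, and Lemma~\ref{variance} says nothing about them. However, by \eqref{crude} it nearly vanishes along a deterministic curve, and this will be enough.

We use the following consequence of Lagrange interpolation. Fix $J=1000$ and $\varrho=N^{-1/J}$. Let $e$ be an analytic function on $\mathbb D$ with values in a Banach space, bounded by $C$. Suppose that $\|e\|\le\varepsilon$ at $J+1$ points whose distances from $\xi_N$ are $\varrho,2\varrho,\dots,(J+1)\varrho$. These points are $\varrho$-separated. Interpolating the Taylor polynomial of degree $J$, we see that the Taylor coefficients of $e$ at $\xi_N$ satisfy
\begin{equation}\label{interp}
\|e_j\|\le C\varrho^{-j}(\varepsilon+\varrho^{J+1}),\qquad j\le J.
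\end{equation}

\begin{Proposition}\label{rigid}
Let $f_j=\partial_\xi^j\cF(E_N,\xi_N)/j!$ and $U=\partial_z\cF(E_N,\xi_N)$. Then
\[
\|f_0\|_2+\|f_1+\kappa_NU\|_2=O(N^{-9/10}),\qquad \|f_2\|_2=O(N^{-1/2}),\qquad\|f_3-\beta U\|_2\to0.
\]
There is $c_0>0$ such that $\mathbb P(U>-c_0)\to0$.
\end{Proposition}

\begin{proof}
Put $z=E_N+i\eta$ and $m(\eta)=|y_N(z)-\xi_N|$. Let $\eta_0$ be small and fixed, and let $N^{-1/4}\le\eta\le\eta_0$. If $y_N(z)\in\mathbb D$, then \eqref{crude} and Proposition~\ref{curve} give
\begin{equation}\label{oncurve}
|z-\zeta_N(y_N(z))|\le CN^{-1}\eta^{-2}\le\eta/2,
\end{equation}
and so $m(\eta)\asymp\eta^{1/3}$ by \eqref{cubic}. At $\eta=\eta_0$ we do have $y_N(z)\in\mathbb D$, because $y_N\to y_\mu$. By continuity, $y_N(z)$ stays in $\mathbb D$ on the whole range.

We can therefore choose values $\eta\asymp\varrho^3$ with $m(\eta)=\varrho,\dots,(J+1)\varrho$. Consider the $L^2$-valued function $e(\xi)=\cF(\zeta_N(\xi),\xi)$. By \eqref{crude} and \eqref{oncurve}, its norm at the corresponding points $y_N(z)$ is $O(N^{-1}\varrho^{-6})$. So $\|e_j\|_2=O(N^{-9/10})$ for $j\le3$ by \eqref{interp}. The three estimates now follow from
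\[
e_0=f_0,\qquad e_1=f_1+\kappa_NU,\qquad e_2=f_2+O(\kappa_N),\qquad e_3=f_3+\tfrac16\zeta_N'''(\xi_N)U+O(\kappa_N).
\]
Finally, $f_1\to0$ in $L^2$, so \eqref{third} gives $\beta U\le-d^{-2}+o(1)$ in probability.
\end{proof}

\begin{Proposition}\label{apriori}
We have $|y_N(E_N+i\eta)-\xi_N|\le C\eta^{1/3}$ for $\ell_N\le\eta\le\eta_0$.
\end{Proposition}

\begin{proof}
Keep the notation $z$ and $m$. Put $a=\eta^{1/3}$, so that $(N\eta)^{-1}\le Ca$ and $N^{-1/2}\le Ca^2$. By the same continuity argument, it suffices to prove $m\le Ca$ when $y_N(z)\in\mathbb D$.

Take $\xi=y_N(z)$ in \eqref{Jj}, multiply by $\delta^{j-1}$ and sum over $1\le j\le8$. The sum telescopes, and we get
\begin{equation}\label{taylor}
\sum_{j=0}^7\frac{\delta^j}{j!}\,\partial_\xi^j\cF(z,y_N(z))=\delta^8s_8-\sum_{j=1}^8\delta^{j-1}\cJ_{B_j}.
\end{equation}
We take expectations. First, $\E|\delta^8s_8|\le Ca^8/\eta\le Ca^3$. Next, by \eqref{loop},
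\[
\E[\delta^{j-1}\cJ_{B_j}]=-(j-1)N^{-2}\,\E[\delta^{j-2}\tr(G^3B_j)].
\]
Here $|\tr(G^3B_j)|\le C\eta^{-2}\im s$ and $\|\im s\|_2\le m+Ca$. So the right side of \eqref{taylor} has expectation $O(a^3+a^2m)$.

On the left side, Proposition~\ref{rigid} and Taylor's formula give
\[
\|\partial_\xi\cF(z,y_N(z))\|_2\le C(a^2+m^2),\qquad\|\partial^2_\xi\cF(z,y_N(z))\|_2\le C(a+m).
\]
Together with \eqref{delta}, this shows that $|F_N(z,y_N(z))|\le C(a^3+a^2m+am^2)$. On the other hand, Proposition~\ref{curve}(c) and \eqref{cubic} give $|F_N(z,y_N(z))|\ge cm^3-C(a^3+a^2m)$. Hence $m\le Ca$.
\end{proof}

\section{The scaling limit}\label{sec:3}

\subsection{Differential equations for the ratio of $\tau$-functions}

Write $\ell=\ell_N$, $z=E_N+\ell u$, $w=E_N+\ell v$ and $x_i=E_N+\ell u_i$. Put $h=1/(N\ell)$, so that
\begin{equation}\label{scales}
h=(\beta N)^{-1/4},\qquad\beta h^3=\ell,\qquad\kappa_Nh=\sigma_N\ell.
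\end{equation}
Define
\[
X(u)=\chi(z)e^{-N(V(z)-\xi_Nz)},\qquad R=\frac{X(u)}{X(v)},\qquad\Phi_N(u,v)=\E R.
\]
Then
\begin{equation}\label{dR}
-h\,\partial_uR=(y(z)-\xi_N)R,\qquad h\,\partial_vR=(y(w)-\xi_N)R.
\end{equation}

Since $N\ell^2\to0$, the function $X(u)$ is a constant multiple of $e^{-\omega_Nu}\prod_i(u-u_i)$, up to a deterministic factor which tends to $1$ locally uniformly. The modulus of this product increases with $|\im u|$. Its logarithmic derivative is $-\mathcal S(u)$, where
\[
\mathcal S(u)=\omega_N+\sum_i\frac1{u_i-u}=\frac{y(z)-\xi_N}h+o(1).
\]
This is a Herglotz function, so $|\mathcal S(u)|\le C|\mathcal S(i)|$ on compact subsets of $\C\setminus\R$. By Proposition~\ref{apriori} and Lemma~\ref{variance},
\begin{equation}\label{subg}
\E e^{a|\mathcal S(i)|}\le Ce^{Ca^2},\qquad a\ge0.
\end{equation}
It follows that $R$ is bounded in every $L^p$, locally uniformly for $u\in\C$ and $v\in\C\setminus\R$. So $(\Phi_N)$ is a normal family.

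Let $\Phi$ be a limit point on $\C\times\C_+$, where $\C_+$ is the upper half-plane. By what has just been said:
\begin{itemize}
\item[(i)] $\Phi(v,v)=1$;
\item[(ii)] $|\Phi(ia,ib)|\le1$ for $0<a\le b$;
\item[(iii)] the function $S_*(v)=-\Phi_u(v,v)=\lim\E\mathcal S(v)$ has nonnegative imaginary part.
\end{itemize}
Introduce the following operator on pairs of functions of $(u,v)$:
\[
\cD\begin{pmatrix}f\\ g\end{pmatrix}=\begin{pmatrix}-f_u+\dfrac{f-g}{u-v}\\[2ex] g_v-\dfrac{f-g}{u-v}\end{pmatrix}.
\]

\begin{Proposition}\label{pde}
We have
\[
(\cD^3-\sigma\cD)\begin{pmatrix}\Phi\\ \Phi\end{pmatrix}+\begin{pmatrix}u\Phi\\ v\Phi\end{pmatrix}=0.
\]
\end{Proposition}

\begin{proof}
We work on compact subsets of $\{u,v\in\C_+,\ u\ne v\}$. All error terms are analytic in $(u,v)$, so the estimates may be differentiated.

We do not know that $U$ concentrates, so we divide by it. Let $\varphi$ be smooth and bounded with bounded derivative, and let $\varphi(x)=1/x$ for $x\le-c_0$. Then $U\varphi(U)\to1$ in every $L^p$. Put $\tilde R=\varphi(U)R$. With $\xi=\xi_N$ in \eqref{Jj}, let
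\[
\mathbf s_j=\E\left[\tilde R\begin{pmatrix}s_j(z)\\ s_j(w)\end{pmatrix}\right],\qquad
\mathbf q_j=\E\left[\tilde R\begin{pmatrix}q_j(z)\\ q_j(w)\end{pmatrix}\right].
\]
The derivative of $R$ in a direction $Y$ is $R\Tr[(G(z)-G(w))Y]$. By the resolvent identity,
\begin{gather*}
\partial_{G(z)B_j}R=NR\Big(s_j'(z)-\frac{s_j(z)-s_j(w)}{z-w}\Big),\\
\partial_{G(w)B_j}R=NR\Big(\frac{s_j(z)-s_j(w)}{z-w}-s_j'(w)\Big).
\end{gather*}
The variable $U$ is the normalized trace of a polynomial in $M$ and $B_1$. So the derivative of $\varphi(U)$ contributes $O(N^{-2}\ell^{-1})=o(\ell)$ to the right side of \eqref{loop}. Apply \eqref{loop} to $\tilde R$ at $z$ and at $w$, and use \eqref{Jj} and \eqref{dR}. The result is
\[
\mathbf s_{j-1}=\mathbf q_j+h\cD\mathbf s_j+o(\ell).
\]
We iterate seven times. Since $\mathbf s_7=O(1/\ell)$ and $h^7/\ell=O(N^{-1})=o(\ell)$, we get
\[
\mathbf s_0=\sum_{j=0}^6(h\cD)^j\mathbf q_{j+1}+o(\ell).
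\]
On the other hand, \eqref{dR} gives
\[
\mathbf s_0=h\cD\begin{pmatrix}\E\tilde R\\ \E\tilde R\end{pmatrix}+\begin{pmatrix}\xi_N-V'(z)\\ \xi_N-V'(w)\end{pmatrix}\E\tilde R.
\]
The Taylor coefficients of $\cF(z,\cdot)$ at $\xi_N$ are $\cF_0=\xi_N-V'(z)-q_1$, $\cF_1=1-q_2$ and $\cF_j=-q_{j+1}$ for $j\ge2$. Subtracting the two expressions for $\mathbf s_0$, we find
\begin{equation}\label{quantum}
\sum_{j=0}^6(h\cD)^j\,\E\left[\tilde R\begin{pmatrix}\cF_j(z)\\ \cF_j(w)\end{pmatrix}\right]=o(\ell).
\end{equation}
By Proposition~\ref{rigid} and \eqref{scales}, up to errors $o(\ell)$ in $L^2$ we have
\[
\cF_0(z)=\ell uU,\qquad h\cF_1(z)=-\ell\sigma U,\qquad h^3\cF_3(z)=\ell U,
\]
and $h^j\cF_j(z)=0$ for the other $j$. The same holds at $w$ with $v$ in place of $u$. Divide \eqref{quantum} by $\ell$ and use $\E[\tilde RU]\to\Phi$.
\end{proof}

\subsection{Solution of the equations}

Let $\Gamma_+$ be a smooth curve in $\C_+$ from $e^{3i\pi/4}\infty$ to $e^{i\pi/4}\infty$ which crosses $i\R$ once.

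\begin{Proposition}\label{solution}
The limit point $\Phi$ is unique, and
\begin{equation}\label{Phi}
\Phi(u,v)=-\frac1{2\pi i}\int_{-i\infty}^{i\infty}\!\int_{\Gamma_+}(S^2+ST+T^2-\sigma)\,e^{\theta(S;u)-\theta(T;v)}\,dT\,dS.
\end{equation}
\end{Proposition}

\begin{proof}
\textit{Separation of variables.} By (i), the function $H=(\Phi_u+\Phi_v)/(u-v)$ is analytic on $\C\times\C_+$. Direct calculation gives
\[
\cD^2\begin{pmatrix}\Phi\\ \Phi\end{pmatrix}=\begin{pmatrix}\Phi_{uu}-H\\ \Phi_{vv}+H\end{pmatrix},\qquad
\cD^3\begin{pmatrix}\Phi\\ \Phi\end{pmatrix}=\begin{pmatrix}-\Phi_{uuu}+2H_u-H_v\\ \Phi_{vvv}+2H_v-H_u\end{pmatrix}.
\]
Put $L=-\partial_u^3+\sigma\partial_u+u$ and $L^*=\partial_v^3-\sigma\partial_v+v$. Proposition~\ref{pde} becomes
\begin{equation}\label{two}
L\Phi+2H_u-H_v=0,\qquad L^*\Phi+2H_v-H_u=0.
\end{equation}
We subtract these equations and use
\[
\Phi_{uuu}+\Phi_{vvv}=(u-v)(H_{uu}-H_{uv}+H_{vv})+3H_u-3H_v.
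\]
This gives
\begin{equation}\label{concomitant}
\Phi=H_{uu}-H_{uv}+H_{vv}-\sigma H.
\end{equation}
Now apply $\partial_u+\partial_v$ to each equation in \eqref{two} and use \eqref{concomitant}. We obtain $LH=0$ and $L^*H=0$. Hence $H=\sum_{j=1}^3\phi_j(u)g_j(v)$ for any basis $(g_j)$ of $\ker L^*$, with $\phi_j\in\ker L$.

\textit{Facts about $L$ and $L^*$.} Both equations are of Laplace type. The solutions of $L\phi=0$ are
\begin{equation}\label{laplace}
\phi(u)=\sum_{d^4=1}\lambda_d\int_0^{d\infty}e^{\theta(S;u)}dS,\qquad\sum\lambda_d=0.
\end{equation}
The integrals of $e^{-\theta(T;v)}$ over $\Gamma_+$ and over its rotations by $i$, $-1$, $-i$ lie in $\ker L^*$, and any three of them form a basis. Let $g_+$ and $g_\circ$ be the integrals over $\Gamma_+$ and $i\Gamma_+$. Deforming the contours to rays shows that $g_+$ is bounded for $|\arg v-\pi/2|\le\pi/4$, and $g_\circ$ is bounded for $|\arg v|\le\pi/4$.

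In every sufficiently narrow sector, $\ker L^*$ has a basis with
\[
g_j(v)=\exp\big(\tfrac34vT_j+O(|v|^{2/3})\big),\qquad g_j^{(k)}/g_j\sim T_j^k,
\]
where the $T_j$ are the cube roots of $-v$. Likewise $\ker L$ has a basis with the opposite exponents \cite[Theorem~19.1]{Wa}.

\textit{Dependence on $v$.} Take such a basis along $v=ib$, $b\to+\infty$. One element, say $g_1$, decays. The other two grow, and $\arg(g_2/g_3)$ tends to infinity in modulus. Therefore $\alpha_2(1+o(1))g_2+\alpha_3(1+o(1))g_3$ is unbounded unless $\alpha_2=\alpha_3=0$. In particular $g_1$ is a multiple of $g_+$. By \eqref{concomitant},
\[
\Phi(u,ib)=\sum_jg_j(ib)\,T_j^2\,(\phi_j(u)+o(1)),
\]
where the terms with $\phi_j\equiv0$ are absent. Choose $u=ia$, $a>0$, away from the zeros of the remaining $\phi_j$. Then (ii) forces $\phi_2\equiv\phi_3\equiv0$. Thus $H=\phi(u)g_+(v)$ with $\phi\in\ker L$.

\textit{Dependence on $u$.} We have $\phi(v)g_+(v)=H(v,v)=-S_*'(v)$. By (iii), this is bounded at infinity along every ray in $\C_+$.

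Consider the ray $\arg v=\varepsilon$ with $\varepsilon>0$ small. On it one basis element of $\ker L^*$ decays, so it is a multiple of $g_\circ$, and the other two grow at different rates. Since $g_+$ is not a multiple of $g_\circ$, it grows on this ray. Hence $\phi$ does not contain the growing basis element of $\ker L$ in the sector $0\le\arg u\le\varepsilon$. The other two elements decay in this sector, so $\phi$ is bounded on $\R_+$.

By the symmetry $v\mapsto-\bar v$, $\phi$ is also bounded on $\R_-$. In \eqref{laplace}, only the term $d=-1$ is unbounded on $\R_+$, and only the term $d=1$ is unbounded on $\R_-$. So $\lambda_{\pm1}=0$, and \eqref{concomitant} gives \eqref{Phi} up to a constant factor.

\textit{Normalization.} Put $\mathcal E=e^{\theta(S;u)-\theta(T;v)}$. Then
\begin{equation}\label{parts}
(S^2+ST+T^2-\sigma)\mathcal E=(\partial_S+\partial_T)\frac{\mathcal E}{T-S}+(u-v)\frac{\mathcal E}{T-S}.
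\end{equation}
For $u=v$, the inner integral in \eqref{Phi} is therefore the derivative in $S$ of $\int_{\Gamma_+}\mathcal E\,dT/(T-S)$. This function vanishes at $\pm i\infty$, and it jumps by $2\pi i$ when $S$ crosses $\Gamma_+$ upwards. So the double integral equals $-2\pi i$, and (i) fixes the constant.
\end{proof}

\subsection{Convergence of the kernel}

We now finish the \textit{proof of Theorem}~\ref{T1}. It suffices to consider the entire function
\[
k_N(u,v)=\ell K_N(z,w)\,e^{-N(V(z)-\xi_Nz)+N(V(w)-\xi_Nw)}.
\]

We first show that $k_N$ is locally bounded. Define $X_0$ and $\mathcal S_0$ like $X$ and $\mathcal S$, but with $x_1$ left out. Then $|\mathcal S_0(i)-\mathcal S(i)|\le1$. By \eqref{density} and \eqref{Kint},
\[
k_N(u,v)=\int X_0(u)X_0(v)\,\mathcal I(v)\,d\pi(x_2,\dots,x_N),
\]
where $\pi$ is a positive measure and $\mathcal I(v)=e^{NV(w)-2N\xi_Nw}I(w,x_2,\dots,x_N)$. Up to a deterministic factor $1+o(1)$, the function $\mathcal I$ is the Laplace transform of a positive measure.

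Let $u,v$ be bounded, and let $\langle\cdot\rangle$ denote the average over $J_v=[\re v-1,\re v+1]$. By log-convexity,
\[
\log|\mathcal I(v)|\le\langle\log\mathcal I\rangle+o(1).
\]
We also have $\langle\log(1+(\cdot-u_j)^{-2})\rangle\le C/(1+u_j^2)$, and the sum of $1/(1+u_j^2)$ over $j\ge2$ is $\im\mathcal S_0(i)$. Comparing $X_0$ on $J_v$ with $X_0$ on $J_v+i$, we get
\[
\log|X_0(u)|\le\langle\log|X_0|\rangle+C(1+|\mathcal S_0(i)|),
\]
and the same bound holds at $v$. Jensen's inequality now gives
\[
|k_N(u,v)|\le\int e^{C(1+|\mathcal S_0(i)|)}\langle X_0^2\,\mathcal I\rangle\,d\pi\le C\,\E\big[\#\{j:u_j\in J_v\}\,e^{C|\mathcal S(i)|}\big].
\]
The number of points in $J_v$ is at most $C\im\mathcal S(i)$. So the right side is bounded by \eqref{subg}.

Let $\Phi_N^\pm$ be the restrictions of $\Phi_N$ to $\pm\im v>0$. By \eqref{Lambda} and the Plemelj formula, both extend to entire functions, and
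\begin{equation}\label{jump}
\Phi_N^+-\Phi_N^-=-2\pi i\,(u-v)k_N .
\end{equation}
For bounded real $a$ and $0<b\le1$ we have $|X(a+i)/X(a+ib)|\le Cb^{-\im\mathcal S(a+i)}$. By \eqref{subg}, \eqref{jump} and the bound on $k_N$, it follows that
\[
\log|\Phi^\pm_N(u,v)|\le C\big(1+\log^2|\im v|\big)
\]
on compact subsets of $\C^2$. The right side is locally integrable and the left side is subharmonic in $v$. So $\Phi_N^\pm$ are locally bounded.

By Proposition~\ref{solution} and Vitali's theorem, $\Phi_N^+\to\Phi$ locally uniformly on $\C^2$. Also $\Phi_N^-(u,v)\to\overline{\Phi(\bar u,\bar v)}$, which is \eqref{Phi} with $\Gamma_+$ replaced by its complex conjugate $\Gamma_-$. The contour $\Gamma_+-\Gamma_-$ can be deformed to $\Gamma$, which does not meet $i\R$. On it the first term on the right of \eqref{parts} integrates to zero. So \eqref{jump} gives $(u-v)k_N\to(u-v)K^{\rm Pe}_\sigma$. Since $(k_N)$ is a normal family, the theorem follows. \qed

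\section{The location of the critical window}\label{sec:4}

\subsection{Families which cross a cusp}

Here we give the \textit{proof of Corollary}~\ref{C1}. Proposition~\ref{curve} applies along every sequence $\lambda_N\to0$. Hence $\zeta_N$ is defined, and is as close to $\zeta$ as we wish, for all small $|\lambda|$ and all large $N$. Moreover $\kappa_N(\lambda)$ is continuous in $\lambda$.

Fix a small $\lambda\ne0$. Let $\zeta^\lambda$ be a limit point of the functions $\zeta_N$, and let $\kappa$ be its slope at the inflection point. Then $\kappa$ is the maximum of $(\zeta^\lambda)'$ on a real neighborhood of $\xi_0$. By \eqref{crude} and analytic continuation, $y_{\mu_\lambda}$ is a branch of the three-valued inverse of $\zeta^\lambda$ on a fixed upper half-disc around $E$. At both ends of the diameter this branch is close to $y_{\mu_0}$, and so it is not real there.

If $\kappa\ge0$, then $\zeta^\lambda$ has a real critical point. All three preimages of its critical value are real, so the density of $\mu_\lambda$ vanishes there. If $\kappa\le0$, then a non-real branch can become real at one point at most, so there is no gap. The hypotheses therefore show that $\kappa$ has the sign of $\lambda$.

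Thus $\sigma_N(\pm\lambda)\to\pm\infty$ for every small $\lambda>0$. By the intermediate value theorem there are $\lambda_N\to0$ with $\sigma_N(\lambda_N)=\sigma$, and Theorem~\ref{T1} applies. \qed

\subsection{Convex potentials}\label{subsec:convex}

We compare the model of size $N$ with the model of size $2N$ whose source is $A\otimes I_2$. The tool is the viscous Hamilton--Jacobi equation for the free energy. Its use for matrix integrals goes back to \cite{Ma}; see \cite{Je} for convex potentials.

Let $W\in C^2(\R)$ with $0\le W''\le C$ and $|W'(0)|\le C$. Let $\mathcal G$ be an $n\times n$ Hermitian matrix with density proportional to $e^{-n\Tr\mathcal G^2/2}$. For Hermitian $B$ put
\[
\Psi_n(B,t)=-n^{-2}\log\E\exp\big(-n\Tr W(B+\sqrt t\,\mathcal G)\big).
\]

\begin{Lemma}\label{doubling}
For bounded $t\ge0$,
\[
|\Psi_N(B,t)-\Psi_{2N}(B\otimes I_2,t)|\le CN^{-10/9}(1+\tr B^2).
\]
\end{Lemma}

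\begin{proof}
In the Hilbert--Schmidt metric,
\begin{equation}\label{HJ}
\partial_t\Psi_n=\frac1{2n}\nabla^2\Psi_n-\frac n2|\nabla\Psi_n|^2,\qquad\Psi_n(B,0)=\frac1n\Tr W(B),
\end{equation}
where $\nabla^2$ is the Laplacian. We have $0\le\operatorname{Hess}\Psi_n\le C/n$. The lower bound is Pr\'ekopa's theorem, and the upper bound follows by differentiating twice.

\textit{The equation for the doubled model.} Put $\tilde\Psi(B,t)=\Psi_{2N}(B\otimes I_2,t)$. By unitary invariance we may take $B$ diagonal. Let $i,i'$ be the two indices of $B\otimes I_2$ which come from the index $i$ of $B$, and let $\partial_i$ be the derivative in the entry $(i,i)$.

Compute $\nabla^2\Psi_{2N}$ in the basis $e\otimes\varsigma/\sqrt2$. Here $e$ runs over the standard orthonormal basis of Hermitian matrices, and $\varsigma$ is $I_2$ or a Pauli matrix. The matrix $B\otimes I_2$ is fixed by conjugation with the block-diagonal group $\mathrm U(2)^N$. So for off-diagonal $e$ the second derivative does not depend on $\varsigma$. For diagonal $e$, each Pauli matrix gives the value for $I_2$ minus $2\partial_i\partial_{i'}\Psi_{2N}$. Hence
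\[
\nabla^2\Psi_{2N}=2\nabla^2\tilde\Psi-6\Sigma,\qquad\Sigma:=\sum_{i=1}^N\partial_i\partial_{i'}\Psi_{2N}(B\otimes I_2,t).
\]
Also $|\nabla\Psi_{2N}|^2=\frac12|\nabla\tilde\Psi|^2$. Thus $\tilde\Psi$ satisfies \eqref{HJ} with $n=N$, with the same initial value and with the extra term $-3\Sigma/(2N)$.

\textit{Estimate of $\Sigma$.} Each term of $\Sigma$ is $O(1/N)$. It equals $-t^{-2}\Cov(M_{ii},M_{i'i'})$, where $n=2N$ and $M$ has density proportional to
\[
\exp\Big(-n\Tr\big[W(M)+(M-B\otimes I_2)^2/(2t)\big]\Big).
\]
This density is strongly log-concave with constant $n/t$. So a centered linear functional of norm one has $L^p$ norm at most $C_p\sqrt{t/N}$.

Take a group of $m$ eigenvalues of $B$ of diameter $l$, and move them linearly to a common value. Along this path the derivative of the covariance is $n/t$ times a third cumulant. By H\"older's inequality, the covariance changes by at most $C(t/N)\,l\sqrt{mN/t}$. At the end of the path the $2m$ diagonal entries of the group are exchangeable, and their sum has variance at most $Cmt/N$. So the covariance of two different entries is $O(t/(mN))$. For $i$ in the group we get
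\[
|\partial_i\partial_{i'}\Psi_{2N}|\le\frac C{Nt}\Big(\frac1m+l\sqrt{\frac{mN}t}\Big).
\]

Let $m=\lceil N^{1/6}\rceil$. Split the eigenvalues in $[-N^{1/12},N^{1/12}]$ into consecutive groups of size $m$. Their diameters add up to at most $2N^{1/12}$. At most $m+N^{5/6}\tr B^2$ eigenvalues of $B$ belong to no group. Summing, we obtain
\begin{equation}\label{Sigma}
|\Sigma|\le C\min\big(1,\,t^{-3/2}N^{-1/6}\big)+CN^{-1/6}\tr B^2 .
\end{equation}

\textit{Conclusion.} The difference $D=\Psi_N-\tilde\Psi$ vanishes at $t=0$, grows at most quadratically, and solves
\[
\partial_tD=\frac1{2N}\nabla^2D+\mathbf b\cdot\nabla D+\frac{3\Sigma}{2N},\qquad\mathbf b=-\frac N2\big(\nabla\Psi_N+\nabla\tilde\Psi\big).
\]
The drift $\mathbf b$ is Lipschitz with constant $C$. It also satisfies $|\mathbf b(0,t)|\le C\sqrt N$. Indeed $n\nabla\Psi_n=\E W'(M)$, and at $B=0$ the identity $\E\Tr[MW'(M)+M^2/t]=n$ gives $\E\Tr M^2\le Cn$. So the diffusion $B_s$ with this generator, started at $B$, satisfies $\E\tr B_s^2\le C(1+\tr B^2)$. The integral over $t$ of the minimum in \eqref{Sigma} is $O(N^{-1/9})$. The Feynman--Kac formula now proves the lemma.
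\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $\gamma=\frac12\min V''$. Let $\tilde V$ equal $V$ on a large interval, and continue it outside by its quadratic Taylor polynomials at the endpoints. By Lemma~\ref{confine}, replacing $V$ by $\tilde V$ changes \eqref{model} by $O(e^{-N})$ in total variation.

Let $g(x)$ be the real or imaginary part of $1/(x-z)$, where $\eta=\im z\le1$. For $|\varepsilon|\le c\eta^3$, Lemma~\ref{doubling} applies to $W=\tilde V+\varepsilon g-\gamma x^2/2$, with $t=1/\gamma$ and $B=A/\gamma$. At $\varepsilon=0$ the derivative of $\Psi_N$ in $\varepsilon$ is $\E\tr g(M)$ for the model with potential $\tilde V$. For all these $\varepsilon$ the second derivative is $-\Var\Tr g(M)$, which is $O(\eta^{-2})$ by Lemma~\ref{variance}. The same holds for $\Psi_{2N}$.

Compare the two difference quotients with step $\varepsilon=c\eta^3N^{-5/9}$. This shows that doubling the model changes $y_N(z)$ by $O(N^{-5/9}\eta^{-3})$. Summing over repeated doublings, we see that $\mu_N^*$ exists, and that $y_N^*:=y_{\mu_N^*}$ satisfies
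\begin{equation}\label{rate}
|y_N(z)-y_N^*(z)|\le CN^{-5/9}\eta^{-3}.
\end{equation}

The same estimate shows that the sources $A_N\otimes I_{2^{j(N)}}$ satisfy (A1)--(A3) with the same $\mu$, for any choice of $j(N)$. Apply Proposition~\ref{curve} to them and let $j\to\infty$. We obtain functions $\zeta_N^*\to\zeta$ on $\mathbb D$ with $\zeta_N^*(y_N^*(z))=z$ near $E$. Let $\xi_N^*$ be the inflection point of $\zeta_N^*$.

Since $\sigma_N^*$ is bounded, $|y_N^*(E_N^*+i\eta)-\xi_N^*|\asymp\eta^{1/3}$ for $N^{-1/4}\le\eta\le\eta_0$. Choose points $y_N^*(E_N^*+i\eta)$ at distances $\varrho,\dots,(J+1)\varrho$ from $\xi_N^*$; then $\eta\asymp\varrho^3$. By \eqref{rate}, \eqref{crude} and Proposition~\ref{curve}(c), we have $\zeta_N-\zeta_N^*=O(N^{-5/9}\varrho^{-9})$ at these points. By \eqref{interp} with center $\xi_N^*$, the Taylor coefficients of $\zeta_N-\zeta_N^*$ of order at most $2$ are
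\[
O(N^{-5/9}\varrho^{-11})=o(N^{-1/2}).
\]
As $\zeta'''(\xi_0)\ne0$, this gives $\xi_N-\xi_N^*=o(N^{-1/2})$, $E_N-E_N^*=o(N^{-1/2})$ and $\sigma_N-\sigma_N^*\to0$.

Finally, suppose that the spectral distribution of $A_N$ is fixed. Then $\mu_N^*$ does not depend on $N$. To see this, let $n\to\infty$ through all sizes compatible with that distribution. By \cite{GZ} the limit of $n^{-2}\log I$ (with normalized Haar measure) exists and depends only on the two limiting spectral distributions. The large deviation principle of \cite{BG}, Varadhan's lemma and Lemma~\ref{confine} then show that $\Psi_n(A/\gamma,1/\gamma)$ converges for each small $\varepsilon$. The second derivatives in $\varepsilon$ are bounded, so the first derivatives converge too. Hence $\mu_N^*=\mu$, $\zeta_N^*=\zeta$ and $\sigma_N^*=0$.
\end{proof}

\subsection{Example}

Cusps occur for potentials of every even degree. Let $V$ be even with nonnegative coefficients and with $\alpha=V''(0)>0$. Write $V'(x)=\alpha x+x^2g(x)$, so that $g$ is odd and nondecreasing. Let $A$ have the eigenvalues $\pm c$, each with multiplicity $N/2$. By symmetry $F_N(-z,-\xi)=-F_N(z,\xi)$. With $m_N=\alpha+\E\tr[Mg(M)]$ we have
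\[
F_N(0,\xi)=\frac{\xi(\xi^2-c^2+m_N)}{\xi^2-c^2},\qquad\partial_zF_N(0,0)=-\alpha-c^{-2}\,\E\tr[Ag(M)].
\]
Since $\log I$ is convex and symmetric, the numbers $\partial_i\log I(x)$ are ordered like the $x_i$. Their sum is $N\Tr A=0$. Chebyshev's sum inequality therefore gives $\E\tr[Ag(M)]\ge0$, so $\partial_zF_N(0,0)\le-\alpha$.

We have $m_N\ge\alpha$, and $m_N=O(c)$ for large $c$ by Lemma~\ref{confine}. So $c^2-m_N$ takes every small value for some $c$ in a fixed compact subset of $(0,\infty)$. Choose $c=c_N$ with $c_N^2-m_N\to0$, and pass to a subsequence along which $c_N$ and $F_N$ converge and (A1) holds.

At $z=0$ the limiting curve has only the triple root $\xi=0$. The derivatives $\partial_zF$ and $\partial_\xi^3F$ are negative there. Hence (A2) and (A3) hold with $E=\xi_0=0$. By symmetry $E_N=\xi_N=\omega_N=0$, and Theorem~\ref{T1} gives
\[
\ell_NK_N(\ell_Nu,\ell_Nv)\to K^{\rm Pe}_\sigma(u,v)\qquad\text{whenever}\qquad
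\sqrt{\frac N\beta}\;\frac{c_N^2-m_N}{\alpha c_N^2+\E\tr[Ag(M)]}\to\sigma .
\]
For $V=x^2/2$ we have $m_N=\beta=1$, and this is the scaling $c=1+\sigma/(2\sqrt N)$ of \cite{BK07}.

\end{document}
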